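\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title[Uniform bounds for toral eigenfunctions]
{Uniform bounds for toral eigenfunctions beyond the sixth moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

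\begin{abstract}
We show that every Laplace eigenfunction on every flat two-dimensional
torus satisfies $\|f\|_{6+\delta}\le C\|f\|_{2}$, where $\delta>0$ and
$C$ are absolute constants. This settles the $L^{6}$ case of a
conjecture of Bourgain, and gives the first uniform bound above the
critical exponent of decoupling. The main ingredient is the
additive-combinatorial argument that bounds six-term spectral
correlations in the work of Krishnapur, Kurlberg and Wigman on nodal
lengths. We apply it to the residues of the frequencies modulo powers
of a large split prime.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the size of Laplace eigenfunctions on
two-dimensional flat tori. On the standard torus $\T=\R^{2}/\Z^{2}$ an
eigenfunction of eigenvalue $4\pi^{2}n$ is a trigonometric polynomial
\begin{equation*}
f(x)=\sum_{\lambda\in\Lambda_{n}}a_{\lambda}e(\langle\lambda,x\rangle),
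\qquad
\Lambda_{n}=\{\lambda\in\Z^{2}:\:\langle\lambda,\lambda\rangle=n\},
\end{equation*}
where $e(t)=\exp(2\pi i t)$. The multiplicities $\NN_{n}=|\Lambda_{n}|$
are unbounded, and so is the ratio $\|f\|_{\infty}/\|f\|_{2}$.
Bourgain \cite{B13} conjectured that nevertheless
\begin{equation}
\label{eq:conj}
\|f\|_{q}\le C_{q}\|f\|_{2}
\end{equation}
for every finite $q$, with $C_{q}$ {\em independent of the eigenvalue}.
For $q\le 4$ this is a classical theorem of Cooke \cite{Co} and
Zygmund \cite{Zy}.

\subsection{Prior work on this problem}

When all the coefficients are equal, the even moments of $f$ count
{\em spectral correlations}. For a finite set $A\subset\R^{2}$ these
are the elements of
\begin{equation*}
S_{2k}(A)=\{(\lambda_{1},\dots,\lambda_{2k})\in A^{2k}:\:
\lambda_{1}+\dots+\lambda_{k}=\lambda_{k+1}+\dots+\lambda_{2k}\}.
\end{equation*}
To find the variance of the nodal length of arithmetic random waves,
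Krishnapur, Kurlberg and Wigman needed the estimate
$|S_{6}(\Lambda_{n})|=o(\NN_{n}^{4})$. Its proof, due to Bourgain,
appears in \cite[Theorem 2.2]{KKW}. The exponent was lowered to $7/2$
by Bombieri and Bourgain \cite{BB}, and to $3+\epsilon$ by Cushman,
Demeter and Wu \cite{CDW}.

For arbitrary coefficients, Guth, Maldague and Wang \cite{GMW} bounded
$\|f\|_{6}/\|f\|_{2}$ by a power of $\log n$, and Li and Yung \cite{LY}
proved that
\begin{equation}
\label{eq:LY}
\|f\|_{6}\ll(\log\NN_{n})^{1/6}\|f\|_{2}.
\end{equation}
The closest work to ours is that of Xie and Zhang \cite{XZ}. They
proved a uniform {\em weak} $L^{6}$ bound, which implies \eqref{eq:conj}
for $q<6$. For equal coefficients they also showed that
\begin{equation}
\label{eq:XZ}
|S_{6}(\Lambda_{n})|\ll\NN_{n}^{3},\qquad
|S_{2k}(\Lambda_{n})|\ll\NN_{n}^{2k-3-c}\quad(k\ge4)
\end{equation}
for some $c>0$. These results leave \eqref{eq:conj} open for every
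$q\ge6$.

\subsection{Our results}

We prove \eqref{eq:conj} for $q=6$ and for a range of larger exponents.
The bound is also uniform in the shape of the torus.

\begin{theorem}
\label{thm:main}
There are absolute constants $\delta\in(0,1]$ and $C$ with the
following property. If $\Lambda\subset\Z^{2}$ is the set of lattice
points on an ellipse, then for all complex numbers $a_{\lambda}$,
\begin{equation*}
\Big\|\sum_{\lambda\in\Lambda}a_{\lambda}e(\langle\lambda,x\rangle)
\Big\|_{L^{6+\delta}(\T)}
\le C\Big(\sum_{\lambda\in\Lambda}|a_{\lambda}|^{2}\Big)^{1/2}.
\end{equation*}
In particular, every Laplace eigenfunction $f$ on a flat $2$-torus of
unit area satisfies
\begin{equation*}
\|f\|_{6}\le\|f\|_{6+\delta}\le C\|f\|_{2}.
\end{equation*}
\end{theorem}

The second statement follows from the first by a linear change of
variables. The number $\delta$ is effective but very small, and we have
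not computed it. We do not prove \eqref{eq:conj} for large $q$.

\subsection{Two consequences}

The proof of \eqref{eq:XZ} uses in an essential way that $\Lambda_{n}$
contains {\em all} the lattice points of its circle
\cite[Section 1.2]{XZ}. For subsets, the best bound for $S_{6}$ had an
extra logarithm \cite{LY}. We can now remove it.

\begin{corollary}
If $A$ is any finite set of rational points on an ellipse, then
\begin{equation*}
|S_{6}(A)|\ll|A|^{3},\qquad
|S_{2k}(A)|\ll|A|^{2k-3-\delta/2}\quad(k\ge4),
\end{equation*}
with absolute implied constants.
\end{corollary}

Indeed, after a dilation $A\subset\Z^{2}$, and then
$|S_{2k}(A)|=\|F\|_{2k}^{2k}$ for
$F=\sum_{\lambda\in A}e(\langle\lambda,x\rangle)$. Combine
Theorem~\ref{thm:main} with $|F|\le|A|$.

\begin{corollary}
If $V\in L^{\infty}(\T)$, $E\in\R$ and $-\Delta u+Vu=Eu$ on $\T$, then
$\|u\|_{6+\delta}\ll(1+\|V\|_{\infty})\|u\|_{2}$.
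\end{corollary}

To see this, let $u_{n}$ be the component of $u$ of eigenvalue
$4\pi^{2}n$. The sum $\sum_{n}(1+|4\pi^{2}n-E|)^{-2}$ is bounded
uniformly in $E$, so Theorem~\ref{thm:main} and the Cauchy--Schwarz
inequality give
$\|u\|_{6+\delta}\ll\sum_{n}\|u_{n}\|_{2}\ll\|u\|_{2}+\|(\Delta+E)u\|_{2}$.

\subsection{Comparing the ellipse to the parabola}

The exponent $6$ is critical for the decoupling theorem of Bourgain and
Demeter \cite{BD}, and curvature alone cannot give
Theorem~\ref{thm:main}. For the lattice points $(m,m^{2})$ on the
parabola, the analogue of \eqref{eq:conj} holds if and only if $q<6$,
and the logarithm in \eqref{eq:LY} is necessary (see \cite{DFGGL}).

The feature of the ellipse that we exploit is that it degenerates to a
pair of lines modulo certain primes $p$. For the circle these are the
primes $p\equiv1\bmod 4$ dividing $n$. Such a prime cuts a function
that maximizes $\|f\|_{q}/\|f\|_{2}$ into two parts, and maximality
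forces them to be large in the same places. If the maximum is large,
we deduce that the frequencies concentrate on a bounded number of
residue classes modulo a power of $p$. Moreover, these classes have
almost as many six-term correlations as possible.

This is the starting point of the argument in \cite[Section 6]{KKW}.
There, the Balog--Szemer\'edi--Gowers theorem and Freiman's theorem are
applied to the set of sums of two frequencies. They place many
frequencies in a progression of bounded dimension, which contradicts a
divisor bound of Chang \cite{Ch2}. We run the same argument on the
residue classes. In place of the divisor bound we use the fact that,
for large $p$, such a progression determines only boundedly many
$p$-adic distances.

\subsection{Some other related results}

Several of our tools come from recent work. The interpolation of
projections onto disjoint sectors is taken from \cite{CDW}, and in its
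$p$-adic form from \cite{DFGGL,XZ}. Xie and Zhang also split the circle
at a prime dividing $n$, and close their argument by an extremal
choice. They show that no residue class contains a large proportion of
$\Lambda_{n}$. With arbitrary coefficients heavy classes do occur, and
they are our main difficulty. Lemma~\ref{lem:light} is a version of the
basic step of Wooley's efficient congruencing \cite{Wo}, in the form
given to it by Li \cite{Li}. Small primes are treated by an idea of
Chang \cite{Ch1}.

In incidence geometry, the circle has been separated from the parabola
by the recent power saving for unit distances \cite{OAI}, which we do
not use. For bounds without loss on tori of higher dimension, at large
exponents, see Pezzi \cite{Pe}.

\subsection{Outline of the paper}

In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from a
bilinear estimate, Proposition~\ref{prop:bil}, and state the
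additive-combinatorial input, Theorem~\ref{thm:inverse}.
Section~\ref{sec:arcs} describes the $p$-adic geometry of the ellipse.
The bilinear estimate is reduced to a trilinear one in
Section~\ref{sec:bil}, and the latter is proved in
Section~\ref{sec:tri}. Theorem~\ref{thm:inverse} is proved in
Section~\ref{sec:inverse}, and one square function estimate is
postponed to Section~\ref{sec:square}.

\section{Proof of Theorem \ref{thm:main}}
\label{sec:main}

Throughout, $6\le q\le7$, and the constants implied by $\ll$ are
absolute. We write $\spec f$ for the set of frequencies of a
trigonometric polynomial $f$, and we call $\|f\|_{2}^{2}$ its
{\em mass}. Fix an ellipse with a nonempty set $\Lambda$ of lattice
points, and put
\begin{equation*}
\BB=\{f:\:\spec f\subseteq\Lambda,\ \|f\|_{2}\le1\},\qquad
D=\max_{f\in\BB}\|f\|_{q}.
\end{equation*}
We have to bound $D$.

\subsection{Subgroups and martingales}

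Let $M\subseteq\Z^{2}$ be a subgroup of finite index, and let
$M^{\perp}\subset\T$ be its annihilator. The Fourier projection
$\E_{M}$ onto $M$ is the average over translations by $M^{\perp}$, and
hence a conditional expectation. If $\spec f$ lies in one coset of $M$,
then $|f|$ is invariant under $M^{\perp}$. In general
\begin{equation}
\label{eq:cosets}
\E_{M}|f|^{2}=\sum_{c\in\Z^{2}/M}|f_{c}|^{2},
\end{equation}
where $f_{c}$ is the part of $f$ with frequencies in $c$.

Let $M_{0}\supseteq M_{1}\supseteq\dots\supseteq M_{r}$ be such
subgroups, and suppose that $\spec d_{k}\subseteq M_{k}\setminus M_{k+1}$
for $0\le k<r$. In reverse order the $d_{k}$ are martingale
differences. For $2\le s\le8$ and $\theta_{k}\in\{0,1\}$, Burkholder's
square function inequality \cite[Theorem 3.2]{Bu} gives
\begin{equation}
\label{eq:Burk}
\Big\|\sum_{k}\theta_{k}d_{k}\Big\|_{s}\ll\Big\|\sum_{k}d_{k}\Big\|_{s}
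\ll\Big(\sum_{k}\|d_{k}\|_{s}^{2}\Big)^{1/2}.
\end{equation}
His form of Rosenthal's inequality \cite[Theorem 21.1]{Bu} gives
\begin{equation}
\label{eq:Ros}
\Big\|\sum_{k}d_{k}\Big\|_{s}\ll
\Big\|\sum_{k}\E_{M_{k+1}}|d_{k}|^{2}\Big\|_{s/2}^{1/2}
+\Big(\sum_{k}\|d_{k}\|_{s}^{s}\Big)^{1/s}.
\end{equation}

\subsection{The arithmetic of the frequency set}
\label{sec:arith}

If $|\Lambda|\le4$ then $D\le2$, so we assume that $|\Lambda|\ge5$. An
ellipse is determined by five of its points, and hence ours is defined
over $\Q$. Completing the square, we find an imaginary quadratic field
$\mathbb{K}$, a rational number $n>0$ and an affine bijection
$z:\Q^{2}\to\mathbb{K}$ such that
\begin{equation*}
z(\lambda)\bar z(\lambda)=n\qquad(\lambda\in\Lambda).
\end{equation*}
Let $\ell$ and $\bar\ell$ be the linear parts of $z$ and $\bar z$.

For each prime $p$ that splits in $\mathbb{K}$, choose one of the two
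embeddings $\mathbb{K}\to\Q_{p}$, and let $v_{p}$ be the $p$-adic
valuation. On $\Lambda$ we have $v_{p}(z)+v_{p}(\bar z)=v_{p}(n)$.
Changing the embedding exchanges $z$ and $\bar z$. At a prime of
$\mathbb{K}$ that is fixed by conjugation, the valuation of $z$ is half
that of $n$. So if $v_{p}(z(\lambda))=v_{p}(z(\lambda'))$ for every
split $p$, then $z(\lambda)/z(\lambda')$ is a unit. Consequently
{\em at most six points of $\Lambda$ have the same valuations at all
split primes}.

\subsection{The preparatory results}

\begin{notation}
Let $L\ge3$ and let $p$ be a split prime. We denote by $H(L)$ the
condition
\begin{equation*}
p\ge L,\qquad D\ge L,\qquad 6\le q\le6+1/L.
\end{equation*}
\end{notation}

H\"older's inequality gives
$\|gh\|_{q/2}\le D^{2}\|g\|_{2}\|h\|_{2}$ for $g,h\in\BB$. Under $H(L)$
this is far from sharp when the valuation separates the two spectra.

\begin{proposition}
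\label{prop:bil}
For every $\epsilon>0$ there is an $L$, depending only on $\epsilon$,
such that $H(L)$ implies the following. Let $g,h\in\BB$ and $j\in\Z$,
and suppose that $v_{p}(z)=j$ on $\spec g$ and $v_{p}(z)>j$ on
$\spec h$. Then
\begin{equation*}
\|gh\|_{q/2}\le\epsilon D^{2}\|g\|_{2}\|h\|_{2}.
\end{equation*}
\end{proposition}

The gain comes from the next theorem, which is our counterpart of
\cite[Theorem 2.2]{KKW}. It is the only place where $p$ has to be
large.

\begin{definition}
A subset $X$ of a finite abelian $p$-group is {\em $R$-simple} if the
nonzero elements of $X-X$ have at most $R$ different orders.
\end{definition}

\begin{theorem}
\label{thm:inverse}
For every $\epsilon>0$ there is an integer $R=R(\epsilon)\ge1$ with the
following property. Let $K\ge1$, let the prime $p$ be large enough in
terms of $\epsilon$ and $K$, and let $Z$ be a finite abelian $p$-group.
Suppose that $A_{1},A_{2},A_{3}\subseteq Z$ have at most $K$ elements
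each, and that
\begin{equation}
\label{eq:direct}
|A_{i}+A_{j}|=|A_{i}||A_{j}|\qquad(i\ne j).
\end{equation}
Then, for all functions $c_{i}:Z\to\C$ supported on $A_{i}$,
\begin{equation*}
\|c_{1}*c_{2}*c_{3}\|_{2}\le
\Big(\epsilon\|c_{1}\|_{3/2}+R\max_{X}\|c_{1}\one_{X}\|_{3/2}\Big)
\|c_{2}\|_{3/2}\|c_{3}\|_{3/2}.
\end{equation*}
Here $X$ ranges over the $R$-simple subsets of $A_{1}$, and $Z$ carries
the counting measure.
\end{theorem}

It is essential that $R$ does not depend on $K$.

\subsection{Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:bil}}

There is an absolute constant $C_{1}\ge1$ such that, for $a,b\in\C$,
\begin{equation}
\label{eq:Taylor}
|a+b|^{q}\le|a|^{q}+|b|^{q}+q|a|^{q-2}\operatorname{Re}(\bar ab)
+C_{1}\left(|a|^{q-2}|b|^{2}+|a||b|^{q-1}\right).
\end{equation}
For $|b|\le|a|$ this is Taylor's theorem at $a$. For $|b|>|a|$ it
follows from the mean value theorem at $b$ and the inequality
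$|a|^{q-1}|b|\le|a||b|^{q-1}$.

Let $L$ correspond to $\epsilon=1/(2C_{1})$ in
Proposition~\ref{prop:bil}, and put $\delta=1/L$ and $q=6+\delta$. We
may assume that $D\ge L$. Choose $f\in\BB$ with $\|f\|_{q}=D$;
necessarily $\|f\|_{2}=1$.

We claim that $v_{p}(z)$ is constant on $\spec f$ for every split prime
$p\ge L$. Suppose not, and consider the parts of $f$ with the smallest
and with the largest valuation. One of them has mass at most $1/2$.
After changing the embedding if necessary, it is the one with the
smallest valuation $j$. Call this part $g$, and write
\begin{equation*}
f=g+h,\qquad m=\|g\|_{2}^{2}\in(0,1/2].
\end{equation*}
The spectrum of $h$ lies in one coset of
$M=\{\xi\in\Z^{2}:v_{p}(\ell(\xi))>j\}$, while $\bar hg$ has no
frequency in $M$. Hence $\int|h|^{q-2}\bar hg=0$. By H\"older's
inequality and Proposition~\ref{prop:bil},
\begin{equation*}
\int\left(|h|^{q-2}|g|^{2}+|h||g|^{q-1}\right)
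\le\|gh\|_{q/2}\|g\|_{q}\left(\|h\|_{q}^{q-3}+\|g\|_{q}^{q-3}\right)
\le2\epsilon mD^{q}.
\end{equation*}
Integrating \eqref{eq:Taylor} with $a=h$ and $b=g$, and dividing by
$D^{q}$, we get
\begin{equation*}
1\le(1-m)^{3}+m^{3}+m=1-3m(1-m)+m\le1-m/2.
\end{equation*}
This contradiction proves the claim.

It remains to deal with the split primes $p<L$. Let $u\in\BB$ be
nonzero, and let $u^{[j]}$ be its part with $v_{p}(z)=j$. Pick
$\lambda_{0}\in\spec u$ of maximal valuation, and multiply $u$ by
$e(-\langle\lambda_{0},x\rangle)$. All the $u^{[j]}$ except the last
then become martingale differences for the subgroups
$\{\xi:v_{p}(\ell(\xi))\ge j\}$. So \eqref{eq:Burk} gives
\begin{equation*}
\|u\|_{q}^{2}\le C_{2}\sum_{j}\|u^{[j]}\|_{q}^{2}
\end{equation*}
with an absolute constant $C_{2}\ge1$. Starting from $f$, apply this
for each split $p<L$ in turn. By the claim and
Section~\ref{sec:arith}, each of the final pieces $u$ has at most six
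frequencies, so that $\|u\|_{q}^{2}\le6\|u\|_{2}^{2}$. Therefore
$D^{2}\le6C_{2}^{L}$. \qed

\section{The $p$-adic geometry of the frequency set}
\label{sec:arcs}

From now on we fix an odd split prime $p$, and identify each
$\lambda\in\Lambda$ with $z(\lambda)\in\Q_{p}$. For functions in $\BB$
we define the {\em overlaps}
\begin{equation*}
\Omega(g,h)=D^{-2}\|gh\|_{q/2},\qquad
\Omega(f_{1},f_{2},f_{3})=D^{-3}\|f_{1}f_{2}f_{3}\|_{q/3}.
\end{equation*}
They are symmetric, and subadditive in each argument. By H\"older's
inequality,
\begin{equation}
\label{eq:trivial}
\Omega(f_{1},f_{2},f_{3})\le\Omega(f_{1},f_{2})
\le D^{-1}\|f_{1}\|_{q}\le\|f_{1}\|_{2}.
\end{equation}
We will use these properties without comment.

\subsection{Arcs and sectors}

An {\em arc} is a ball in $\Q_{p}$ that does not contain $0$, that is,
a set $I=z_{0}(1+p^{k}\Z_{p})$ with $z_{0}\ne0$ and $k\ge1$. Its radius
is $\rad I=|z_{0}|_{p}\,p^{-k}$, and its {\em children} are its $p$
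subarcs of radius $p^{-1}\rad I$. Two arcs are either nested or
disjoint. We write $f_{I}$ for the part of $f$ with frequencies in $I$,
and say that $f$ {\em lives on} $I$ if $f=f_{I}$.

The {\em slope} of a nonzero $\xi\in\Z^{2}$ is
$\bar\ell(\xi)/\ell(\xi)\in\Q_{p}$. Since $\bar z=n/z$ on $\Lambda$,
the chord $\lambda-\lambda'$ has slope $-n/(z(\lambda)z(\lambda'))$. So
the chords of $I$ have their slopes in the ball
\begin{equation*}
I^{*}=-nz_{0}^{-2}(1+p^{k}\Z_{p})=\{-n/w^{2}:\:w\in I\}.
\end{equation*}
The {\em sector} $\Sigma_{I}$ is the set of nonzero $\xi\in\Z^{2}$ with
slope in $I^{*}$, and $\Pi_{I}$ is the Fourier projection onto it. Thus
\begin{equation}
\label{eq:chords}
|f_{I}|^{2}=\|f_{I}\|_{2}^{2}+\Pi_{I}|f_{I}|^{2}.
\end{equation}

We call two arcs $I,J$ {\em transversal} if $I^{*}\cap J^{*}=\emptyset$,
or equivalently if $I$ meets neither $J$ nor $-J$. Disjoint subarcs of
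one arc are transversal. Any family of disjoint arcs is the union of
two pairwise transversal families: sort the arcs according to whether
their leading $p$-adic digit is less than $p/2$.

Write $I^{*}=a+p^{w}\Z_{p}$, and for $k\in\Z$ and $i\in\{0,1\}$ let
\begin{equation*}
G_{2k+i}=\{\xi\in\Z^{2}:\:v_{p}(\ell(\xi))\ge k+i,\
v_{p}(\bar\ell(\xi)-a\ell(\xi))\ge k+w\}.
\end{equation*}
These subgroups decrease from $\Z^{2}$ to $\{0\}$, and
\begin{equation}
\label{eq:shell}
\{\xi\in\Sigma_{I}:\:v_{p}(\ell(\xi))=k\}=G_{2k}\setminus G_{2k+1}.
\end{equation}
So the first inequality in \eqref{eq:Burk} shows that
\begin{equation}
\label{eq:sector}
\|\Pi_{I}u\|_{s}\ll\|u\|_{s}\qquad(2\le s\le8).
\end{equation}

\subsection{Light arcs}

\begin{lemma}
\label{lem:square light}
Let $f\in\BB$, and let $I$ range over a family of disjoint arcs with
$\|f_{I}\|_{2}^{2}\le t$. Then
\begin{equation*}
\Big\|\sum_{I}|f_{I}|^{2}\Big\|_{q/2}\ll1+D^{2}t^{1/6}.
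\end{equation*}
\end{lemma}

\begin{proof}
We may assume that the arcs are pairwise transversal, so that their
sectors are disjoint. The operator $(u_{I})\mapsto\sum_{I}\Pi_{I}u_{I}$
is then bounded from $\ell^{2}(L^{2})$ to $L^{2}$. By \eqref{eq:sector}
it is bounded from $\ell^{1}(L^{8})$ to $L^{8}$. The Riesz--Thorin
theorem for mixed norms \cite{BP} shows that it is bounded from
$\ell^{\rho}(L^{q/2})$ to $L^{q/2}$, where
\begin{equation*}
\frac1\rho=\frac12+\frac43\Big(\frac12-\frac2q\Big)\le\frac56.
\end{equation*}
Take $u_{I}=|f_{I}|^{2}$, for which
$\|u_{I}\|_{q/2}\le D^{2}\|f_{I}\|_{2}^{2}$. The lemma follows from
\eqref{eq:chords} and
$(\sum_{I}\|f_{I}\|_{2}^{12/5})^{5/6}\le t^{1/6}$.
\end{proof}

For $0<\epsilon\le1$ we put
\begin{equation*}
\omega_{0}(\epsilon)=(c_{0}\epsilon)^{42},\qquad
\omega(\epsilon)=\omega_{0}\left(\tfrac{\epsilon}{2}\,
\omega_{0}\left(\tfrac{\epsilon}{2}\right)\right),
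\end{equation*}
where $c_{0}\in(0,1)$ is a small absolute constant. Note that
$\omega(\epsilon)\le\omega_{0}(\epsilon)\le\epsilon$.

\begin{lemma}
\label{lem:light}
Let $g,h\in\BB$, and let $M\subseteq\Z^{2}$ be a subgroup of finite
index. Suppose that $\spec g$ lies in one coset of $M$, and that the
classes of $\spec h$ modulo $M$ are cut out by disjoint arcs $I$. If
$D\ge1/\omega_{0}(\epsilon)$ and
$\|h_{I}\|_{2}^{2}\le\omega_{0}(\epsilon)$ for all these $I$, then
$\Omega(g,h)\le\epsilon$.
\end{lemma}

\begin{proof}
Put $t=\omega_{0}(\epsilon)$. Since $|g|$ is invariant under
$M^{\perp}$, \eqref{eq:cosets} and Lemma~\ref{lem:square light} give
\begin{equation*}
\int|g|^{q-2}|h|^{2}=\int|g|^{q-2}\sum_{I}|h_{I}|^{2}\ll D^{q}t^{1/6}.
\end{equation*}
Also $\int|g|^{2}|h|^{q-2}\le D^{q}$. By the Cauchy--Schwarz
inequality, $\int|gh|^{q/2}\ll D^{q}t^{1/12}$. Hence
$\Omega(g,h)\ll t^{1/(6q)}\le c_{0}\epsilon$, and we fix $c_{0}$
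accordingly.
\end{proof}

\subsection{Three transversal arcs}
\label{sec:three}

Let $B_{1},B_{2},B_{3}$ be pairwise transversal arcs, and pick
$a_{i}\in B_{i}^{*}$. For each cyclic permutation $(i,j,k)$ of
$(1,2,3)$ put
\begin{equation*}
\psi_{i}=(a_{j}-a_{k})(\bar\ell-a_{i}\ell),\qquad
\rho_{i}=|a_{i}-a_{j}|_{p}\,|a_{i}-a_{k}|_{p},
\end{equation*}
and define an ultrametric norm by $\|\xi\|=\max_{i}|\psi_{i}(\xi)|_{p}$.
The balls $B_{i}^{*}$ are disjoint. So any slope $\sigma\in B_{i}^{*}$
satisfies $|\sigma-a_{i}|_{p}<|\sigma-a_{j}|_{p}=|a_{i}-a_{j}|_{p}$ for
$j\ne i$. Since
$|a_{j}-a_{k}|_{p}\le\max(|a_{i}-a_{j}|_{p},|a_{i}-a_{k}|_{p})$, it
follows that
\begin{equation}
\label{eq:norm}
|\psi_{i}(\xi)|_{p}<|\psi_{j}(\xi)|_{p}=\|\xi\|=\rho_{i}|\ell(\xi)|_{p}
\qquad(\xi\in\Sigma_{B_{i}},\ j\ne i).
\end{equation}
Consequently, if $\xi_{i}\in\Sigma_{B_{i}}\cup\{0\}$ for each $i$, then
\begin{equation}
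\label{eq:max}
\|\xi_{i}+\xi_{j}\|=\max(\|\xi_{i}\|,\|\xi_{j}\|)\qquad(i\ne j).
\end{equation}
To check this when $\|\xi_{i}\|\ge\|\xi_{j}\|$, apply $\psi_{j}$.

For $b\in\Z$ let
\begin{equation*}
M_{b}=\{\xi\in\Z^{2}:\:\|\xi\|\le p^{-b}\}.
\end{equation*}
The quotient $\Z^{2}/M_{b}$ is a finite $p$-group, in which the class
of $\xi\notin M_{b}$ has order $p^{b}\|\xi\|$. The {\em cells of depth
$b$} in $B_{i}$ are its subarcs of radius
$\min(p^{-b}/\rho_{i},\rad B_{i})$. By \eqref{eq:norm}, two frequencies
in $B_{i}$ are congruent modulo $M_{b}$ exactly when they lie in the
same cell of depth $b$.

\begin{lemma}
\label{lem:children}
Let $g,h\in\BB$ live on transversal arcs $B_{1},B_{2}$. If
$D\ge1/\omega(\epsilon)$ and $\|h_{I}\|_{2}^{2}\le\omega(\epsilon)$ for
every child $I$ of $B_{2}$, then $\Omega(g,h)\le\epsilon$.
\end{lemma}

\begin{proof}
Choose any arc $B_{3}$ transversal to $B_{1}$ and $B_{2}$, for instance
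one on which the valuation is different. Define $b$ by
$p^{-b}=\rho_{2}\rad B_{2}$, so that $\spec h$ lies in one coset of
$M_{b}$. Let $t=\omega_{0}(\epsilon/2)$. By Lemma~\ref{lem:light}, with
the roles of $g$ and $h$ exchanged, the cells $J\subseteq B_{1}$ of
depth $b$ with $\|g_{J}\|_{2}^{2}\le t$ together contribute at most
$\epsilon/2$ to $\Omega(g,h)$.

There are at most $1/t$ other cells $J$. By \eqref{eq:norm}, each
$\spec g_{J}$ lies in one coset of
$M=\{\xi\in M_{b}:|\psi_{1}(\xi)|_{p}<p^{-b}\}$, and the classes of
$\spec h$ modulo $M$ are cut out by the children of $B_{2}$. So
Lemma~\ref{lem:light} gives $\Omega(g_{J},h)\le\epsilon t/2$ for each
of them.
\end{proof}

In either of Lemmas~\ref{lem:light} and~\ref{lem:children}, suppose
that the hypothesis on the masses is dropped. At most
$1/\omega(\epsilon)$ of the $h_{I}$ have mass greater than
$\omega(\epsilon)$. So for $D\ge1/\omega(\epsilon)$ we still have
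\begin{equation}
\label{eq:descent}
\Omega(g,h)\le\epsilon+\omega(\epsilon)^{-1}\max_{I}\Omega(g,h_{I}).
\end{equation}

\section{Proof of Proposition \ref{prop:bil}}
\label{sec:bil}

We derive the bilinear estimate from a trilinear one, which will be
proved in Section~\ref{sec:tri}.

\begin{proposition}
\label{prop:tri}
For every $\epsilon>0$ there is an $L$, depending only on $\epsilon$,
such that $H(L)$ implies the following. If $f_{1},f_{2},f_{3}\in\BB$
live on pairwise transversal arcs, then
$\Omega(f_{1},f_{2},f_{3})\le\epsilon$.
\end{proposition}

In this section and the next, $0<\epsilon<1$. We always take $L$ large
enough in terms of the parameters that have already been chosen. This
ensures the lower bounds on $D$ required in Section~\ref{sec:arcs}.

\subsection{Reduction to two arcs}

Let $g,h$ be as in Proposition~\ref{prop:bil}. By homogeneity we have
to show that $\Omega(g,h)$ is small. The spectrum of $h$ lies in one
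coset of $\{\xi:v_{p}(\ell(\xi))>j\}$. The classes of $\spec g$ modulo
this subgroup are cut out by arcs $A=z_{0}(1+p\Z_{p})$ with
$v_{p}(z_{0})=j$. By \eqref{eq:descent} it suffices to treat the case
where $g$ lives on one such arc.

Now $\spec g$ lies in one coset of
$\{\xi:v_{p}(\bar\ell(\xi))>v_{p}(n)-j\}$. On $\spec h$ we have
$v_{p}(\bar z)<v_{p}(n)-j$. So the classes of $\spec h$ modulo this
subgroup are cut out by disjoint arcs in the variable $\bar z$. The map
$w\mapsto n/w$ takes arcs to arcs, and \eqref{eq:descent} applies
again. We may therefore also assume that $h$ lives on one arc $B$. The
arcs $A$ and $B$ are transversal, because their valuations differ.

Thus Proposition~\ref{prop:bil} is a consequence of the following
statement.

\begin{lemma}
\label{lem:two arcs}
Assume $H(L)$, with $L$ large in terms of $\epsilon$. If $g,h\in\BB$
live on transversal arcs $A,B$, then $\Omega(g,h)\ll\epsilon$.
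\end{lemma}

\subsection{Proof of Lemma \ref{lem:two arcs} assuming Proposition \ref{prop:tri}}

Put
\begin{equation*}
\eta=\epsilon^{12},\qquad t=(\epsilon\eta)^{12},\qquad
u=\omega(\epsilon t).
\end{equation*}
Call a subarc $V\subseteq B$ {\em heavy} if $\|h_{V}\|_{2}^{2}>\eta$,
and {\em light} otherwise. By \eqref{eq:trivial} we may assume that $B$
is heavy. For heavy $V$, let $h^{V}$ be the sum of the $h_{I}$ over the
light children $I$ of $V$. These children, as $V$ varies, are the
maximal light arcs, and so they are disjoint. We have
\begin{equation*}
h=h_{0}+\sum_{V\text{ heavy}}h^{V},
\end{equation*}
where $h_{0}$ consists of the terms of $h$ with
$|a_{\lambda}|^{2}>\eta$. Since $\|h_{0}\|_{\infty}\le\eta^{-1/2}$, we
have $\Omega(g,h_{0})\le\epsilon$.

Consider next the finitely many heavy $V$ with
$0<\|h^{V}\|_{2}^{2}\le t$. The minimal ones among them are disjoint
and heavy. Hence these $V$ can be partitioned into at most $1/\eta$
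chains. Let $V_{1}\supsetneq\dots\supsetneq V_{r}$ be one chain, pick
$\lambda_{0}\in\Lambda\cap V_{r}$, and put
\begin{equation*}
N_{k}=\{\xi:|\ell(\xi)|_{p}\le\rad V_{k}\},\qquad
N_{k}'=\{\xi:|\ell(\xi)|_{p}<\rad V_{k}\}.
\end{equation*}
Then $N_{1}\supseteq N_{1}'\supseteq N_{2}\supseteq\cdots$. For $k<r$
the child of $V_{k}$ that contains $\lambda_{0}$ is heavy. So
$d_{k}=e(-\langle\lambda_{0},x\rangle)h^{V_{k}}$ has its spectrum in
$N_{k}\setminus N_{k}'$. By \eqref{eq:cosets}, $\E_{N_{k}'}|d_{k}|^{2}$
is the sum of $|h_{I}|^{2}$ over the light children of $V_{k}$, and each
of these $h_{I}$ has mass at most $t$. Now \eqref{eq:Ros} and
Lemma~\ref{lem:square light} give
\begin{equation*}
\Big\|\sum_{k\le r}h^{V_{k}}\Big\|_{q}
\ll\left(1+D^{2}t^{1/6}\right)^{1/2}
+D\Big(\sum_{k\le r}\|h^{V_{k}}\|_{2}^{q}\Big)^{1/q}
\ll1+Dt^{1/12}.
\end{equation*}
All the chains together therefore contribute
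$\ll\eta^{-1}(D^{-1}+t^{1/12})\ll\epsilon$ to $\Omega(g,h)$.

At most $1/t$ nonzero terms $h^{V}$ remain. From each of them, remove
the $h_{I}$ of mass at most $u$. By Lemma~\ref{lem:children} this costs
at most $\epsilon t$ for each $V$. We are left with a sum
$h'=\sum_{I}h_{I}$ over at most $1/u$ disjoint light subarcs of $B$.
Expanding $|h'|^{2}$ and using H\"older's inequality, we find that
\begin{equation*}
\Omega(g,h')^{2}=D^{-4}\big\||g|^{2}|h'|^{2}\big\|_{q/4}
\le D^{-2}\Big\|\sum_{I}|h_{I}|^{2}\Big\|_{q/2}
+\sum_{I\ne J}\Omega(g,h_{I},h_{J}).
\end{equation*}
By Lemma~\ref{lem:square light} the first term is
$\ll D^{-2}+\eta^{1/6}\ll\epsilon^{2}$. For $I\neq J$ the arcs $A,I,J$
are pairwise transversal. So Proposition~\ref{prop:tri}, applied with
$\epsilon^{2}u^{2}$, bounds the second term by $\epsilon^{2}$. \qed

\section{Proof of Proposition \ref{prop:tri}}
\label{sec:tri}

Fix pairwise transversal arcs $B_{1},B_{2},B_{3}$, and keep the
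notation of Section~\ref{sec:three}. We first treat functions that
occupy a bounded number of cells, and then reduce the general case to
this one.

\subsection{Boundedly many cells}

A simple set branches only a bounded number of times, so that
\eqref{eq:descent} can be iterated down to a single cell.

\begin{lemma}
\label{lem:simple}
For every $\epsilon>0$ and every integer $R\ge0$ there is an
$\eta\in(0,1)$ with the following property. Let $D\ge1/\eta$ and
$b\in\Z$, and let $g,h\in\BB$ live on $B_{1},B_{2}$. Suppose that the
image of $\spec g$ in $\Z^{2}/M_{b}$ is $R$-simple, and that
$\|g_{I}\|_{2}^{2}\le\eta$ for all cells $I$ of depth $b$. Then
$\Omega(g,h)\le\epsilon$.
\end{lemma}

\begin{proof}
We use induction on $R$. If $g$ lives on one cell of depth $b$, as it
must when $R=0$, then $\Omega(g,h)\le\eta^{1/2}$. Otherwise, let $V$ be
the smallest arc containing $\spec g$. By hypothesis, the distances
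$\|\lambda-\lambda'\|$ within $\spec g$ take at most $R$ values greater
than $p^{-b}$. The largest is $\rho_{1}\rad V$, and it does not occur
within a child $J$ of $V$. So each $g_{J}$ satisfies the hypotheses
with $R-1$ in place of $R$. By \eqref{eq:descent},
\begin{equation*}
\Omega(g,h)\le\epsilon/2+\omega(\epsilon/2)^{-1}\max_{J}\Omega(g_{J},h),
\end{equation*}
and we apply the induction hypothesis with
$\epsilon\,\omega(\epsilon/2)/2$.
\end{proof}

\begin{definition}
Let $g_{1},g_{2},g_{3}\in\BB$ live on $B_{1},B_{2},B_{3}$. They form a
{\em $K$-triple of depth $b$} if each $\spec g_{i}$ meets at most $K$
cells of depth $b$. For the cells $I$ that meet $\spec g_{i}$ we then
write $g_{I}=(g_{i})_{I}$ and $\mu_{I}=\|g_{I}\|_{2}^{2}$, and we put
\begin{equation*}
Q_{i}=\sum_{I\subseteq B_{i}}\mu_{I}^{-1/3}|g_{I}|^{2}.
\end{equation*}
\end{definition}

The proof of the next lemma is left to Section~\ref{sec:square}. Its
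point is that the bound does not grow with $K$.

\begin{lemma}
\label{lem:square}
Assume $H(L)$, with $L$ large in terms of $K$. Then every $K$-triple
satisfies $\|Q_{1}Q_{2}Q_{3}\|_{q/6}\ll D^{6}$.
\end{lemma}

\begin{lemma}
\label{lem:bounded}
For every $\epsilon>0$ there is an $\eta\in(0,1)$ with the following
property. Let $K\ge1$, and assume $H(L)$ with $L$ large in terms of
$\epsilon$ and $K$. If $(g_{1},g_{2},g_{3})$ is a $K$-triple with
$\mu_{I}\le\eta$ for all $I\subseteq B_{1}$, then
$\Omega(g_{1},g_{2},g_{3})\ll\epsilon$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:bounded} assuming Theorem \ref{thm:inverse} and Lemma \ref{lem:square}]
Let $b$ be the depth of the triple. We regard the occupied cells as
elements of $Z=\Z^{2}/M_{b}$. Take $R=R(\epsilon)$ from
Theorem~\ref{thm:inverse} and put $\kappa=(\epsilon/R)^{6}$. Let $\eta$
correspond to $\epsilon\kappa$ and $R$ in Lemma~\ref{lem:simple}. It
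depends only on $\epsilon$.

As long as the cells of $g_{1}$ contain an $R$-simple family $X$ with
$\sum_{I\in X}\mu_{I}>\kappa$, remove this family from $g_{1}$. There
are at most $1/\kappa$ steps. By Lemma~\ref{lem:simple}, each of them
changes the overlap by at most $\epsilon\kappa$. So we may assume that
\begin{equation}
\label{eq:no simple}
\sum_{I\in X}\mu_{I}\le\kappa
\quad\text{for every $R$-simple family $X$ of cells of $g_{1}$.}
\end{equation}

Let $A_{i}\subseteq Z$ be the set of cells of $g_{i}$. By
\eqref{eq:max}, these sets satisfy \eqref{eq:direct}. Fix $x\in\T$, and
let $c_{i}(I)=g_{I}(x)$ for $I\in A_{i}$. For any $X\subseteq A_{i}$,
H\"older's inequality gives
\begin{equation*}
\|c_{i}\one_{X}\|_{3/2}\le
\Big(\sum_{I\in X}\mu_{I}\Big)^{1/6}Q_{i}(x)^{1/2}.
\end{equation*}
Put $G=g_{1}g_{2}g_{3}$. By \eqref{eq:cosets},
Theorem~\ref{thm:inverse} and \eqref{eq:no simple},
\begin{equation*}
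\E_{M_{b}}|G|^{2}(x)=\|c_{1}*c_{2}*c_{3}\|_{2}^{2}
\le4\epsilon^{2}Q_{1}(x)Q_{2}(x)Q_{3}(x).
\end{equation*}
The spectrum of $G$ meets at most $K^{3}$ cosets of $M_{b}$, and hence
$|G|^{2}\le K^{3}\E_{M_{b}}|G|^{2}$. It follows that
\begin{equation*}
\int|G|^{q/3}\le\int|G|^{2}\left(K^{3}\E_{M_{b}}|G|^{2}\right)^{q/6-1}
=K^{(q-6)/2}\int\left(\E_{M_{b}}|G|^{2}\right)^{q/6}.
\end{equation*}
For large $L$ we have $K^{q-6}\le2$. Then
$\|G\|_{q/3}^{2}\ll\epsilon^{2}\|Q_{1}Q_{2}Q_{3}\|_{q/6}$, which is
$\ll\epsilon^{2}D^{6}$ by Lemma~\ref{lem:square}.
\end{proof}

\subsection{Choosing the depth}

Let $T$ be the maximum of $\Omega(f_{1},f_{2},f_{3})$ over all
$f_{i}\in\BB$ living on $B_{i}$, and let $(f_{1},f_{2},f_{3})$ attain
it. To prove Proposition~\ref{prop:tri} it suffices to show that
$T\ll\epsilon$. We may assume that $T>0$, and then $\|f_{i}\|_{2}=1$.
By homogeneity,
\begin{equation}
\label{eq:T}
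\Omega(g_{1},g_{2},g_{3})\le T\|g_{1}\|_{2}\|g_{2}\|_{2}\|g_{3}\|_{2}
\end{equation}
whenever each $g_{i}$ lives on $B_{i}$.

Take $\eta$ from Lemma~\ref{lem:bounded}. Let $f_{1}^{(b)}$ be the part
of $f_{1}$ on those cells of depth $b$ on which it has mass greater
than $\eta$. For very negative $b$ we have $f_{1}^{(b)}=f_{1}$. For
very large $b$ each cell contains at most one frequency, so that
$\|f_{1}^{(b)}\|_{\infty}\le\eta^{-1/2}$. If
$\|f_{1}^{(b)}\|_{2}^{2}>1/2$ for such a large $b$, then
\eqref{eq:trivial} and \eqref{eq:T} give
$T\le\eta^{-1/2}D^{-1}+T/\sqrt2$, and we are done. We may therefore fix
$b$ with
\begin{equation}
\label{eq:depth}
\|f_{1}^{(b)}\|_{2}^{2}\le\tfrac12<\|f_{1}^{(b-1)}\|_{2}^{2}.
\end{equation}
The partitions of $B_{1}$ at depths $b-1$ and $b$ are then different.
So the cells of depth $b$ in $B_{1}$ are the children of those of depth
$b-1$.

Define thresholds $t_{0}\ge t_{1}\ge\dots\ge t_{4}$, depending only on
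$\epsilon$, by
\begin{equation*}
t_{0}=\eta,\qquad t_{k+1}=\omega(\epsilon t_{k}).
\end{equation*}
Write $f_{1}=f_{1}^{+}+f_{1}^{-}+g$. Here $f_{1}^{+}=f_{1}^{(b)}$, and
$f_{1}^{-}$ is the part of $f_{1}$ on the cells of depth $b-1$ on which
it has mass at most $t_{2}$. These two parts have disjoint spectra, and
$\|f_{1}^{\pm}\|_{2}^{2}\le1/2$ by \eqref{eq:depth}. For $i=2,3$ write
$f_{i}=f_{i}^{+}+f_{i}^{-}$, where $f_{i}^{+}$ is the part on the cells
of depth $b$ on which $f_{i}$ has mass greater than $t_{1}$.

The function $f_{1}^{+}$ occupies at most $1/t_{0}$ cells of depth $b$,
and $f_{2}^{+},f_{3}^{+}$ occupy at most $1/t_{1}$ each. Applying
Lemma~\ref{lem:light} with $M=M_{b}$ to each of these cells, we get
\begin{equation*}
\Omega(f_{1}^{+},f_{i}^{-})\le\epsilon,\qquad
\Omega(f_{1}^{-},f_{i}^{+})\le\epsilon\qquad(i=2,3).
\end{equation*}
By \eqref{eq:T} and the Cauchy--Schwarz inequality it follows that
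\begin{equation}
\label{eq:middle}
\begin{split}
T&\le\Omega(g,f_{2},f_{3})+\Omega(f_{1}^{+},f_{2}^{+},f_{3}^{+})
+\Omega(f_{1}^{-},f_{2}^{-},f_{3}^{-})+4\epsilon\\
&\le\Omega(g,f_{2},f_{3})+\frac{T}{\sqrt2}
\left(\|f_{2}^{+}\|_{2}\|f_{3}^{+}\|_{2}
+\|f_{2}^{-}\|_{2}\|f_{3}^{-}\|_{2}\right)+4\epsilon\\
&\le\Omega(g,f_{2},f_{3})+\frac{T}{\sqrt2}+4\epsilon.
\end{split}
\end{equation}

The function $g$ occupies at most $1/t_{2}$ cells of depth $b-1$, and
it has mass at most $\eta$ on every cell of depth $b$. Remove from $g$
the cells of depth $b$ on which its mass is at most $t_{3}$, and call
the result $g_{1}$. By Lemma~\ref{lem:children}, applied to each
occupied cell of depth $b-1$, we have
$\Omega(g-g_{1},f_{2})\le\epsilon$.

Now $g_{1}$ occupies at most $1/t_{3}$ cells of depth $b$. For $i=2,3$,
remove from $f_{i}$ the cells of depth $b$ on which its mass is at most
$t_{4}$, and call the result $g_{i}$. By Lemma~\ref{lem:light},
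$\Omega(g_{1},f_{i}-g_{i})\le\epsilon$.

We have arrived at a $K$-triple with $K=1/t_{4}$, and it satisfies the
hypothesis of Lemma~\ref{lem:bounded}. Hence
\begin{equation*}
\Omega(g,f_{2},f_{3})\le\Omega(g_{1},g_{2},g_{3})+3\epsilon\ll\epsilon.
\end{equation*}
Together with \eqref{eq:middle} this gives $T\ll\epsilon$. Since $K$
depends only on $\epsilon$, so does $L$. \qed

\section{Proof of Theorem \ref{thm:inverse}}
\label{sec:inverse}

We need two theorems from additive combinatorics. For a finite nonempty
subset $W$ of an abelian group, let $\mathsf{E}(W)$ be the number of
solutions of $w_{1}+w_{2}=w_{3}+w_{4}$ in $W$.

\begin{theorem}[Balog--Szemer\'edi--Gowers, see {\cite[Section 2.5]{TV}}]
\label{thm:BSG}
For every $\alpha>0$ there is an $\alpha'>0$ such that, if
$\mathsf{E}(W)\ge\alpha|W|^{3}$, then some $W'\subseteq W$ satisfies
$|W'|\ge\alpha'|W|$ and $|W'+W'|\le|W'|/\alpha'$.
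\end{theorem}

A {\em progression of dimension $r$} is a set
\begin{equation}
\label{eq:GAP}
P=\{\xi_{0}+j_{1}\xi_{1}+\dots+j_{r}\xi_{r}:\:0\le j_{k}<J_{k}\}.
\end{equation}
Because our group has torsion, we use the extension of Freiman's
theorem due to Green and Ruzsa.

\begin{theorem}[{\cite[Theorem 1.1]{GR}}]
\label{thm:GR}
For every $\gamma\ge1$ there is a $\gamma'$ such that the following
holds in any abelian group. If $|W+W|\le\gamma|W|$, then
$W\subseteq P+\Gamma$, where $P$ is a progression of dimension at most
$\gamma'$, $\Gamma$ is a finite subgroup, and
$|P+\Gamma|\le\gamma'|W|$.
\end{theorem}

The following observation takes the place of Chang's divisor bound.

\begin{lemma}
\label{lem:progression}
Let $r,J\ge1$, and let $P$ be a progression of dimension at most $r$ in
a finite abelian $p$-group, with $|P|\le J$. If $p>r!\,J^{r}$, then $P$
is $r$-simple.
\end{lemma}

\begin{proof}
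Write $P$ as in \eqref{eq:GAP}, with $J_{k}=1$ whenever $\xi_{k}=0$. A
nonzero $\xi_{k}$ has order at least $p>J$, so all the $J_{k}$ are at
most $J$. Hence each element of $P-P$ is the image of an integer vector
in $[-J,J]^{r}$. By Cramer's rule, any $r+1$ elements
$w_{0},\dots,w_{r}$ of $P-P$ satisfy a nontrivial relation
$\sum_{i}m_{i}w_{i}=0$ with integers $|m_{i}|\le r!\,J^{r}<p$.

Suppose that the $w_{i}$ are nonzero and have distinct orders. Among
those with $m_{i}\ne0$, let $w_{j}$ have the largest order, $p^{a}$.
Multiplying the relation by $p^{a-1}$ gives $p^{a-1}m_{j}w_{j}=0$. This
is impossible, since $p\nmid m_{j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
In this proof the constants implied by $\lesssim$ and $\gtrsim$ may
depend on $\epsilon$, but on nothing else. Normalize so that
$\|c_{i}\|_{3/2}=1$.

We first pass from functions to sets. For $k\ge0$ let
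\begin{equation*}
Y_{i,k}=\{a\in A_{i}:\:2^{-k-1}<|c_{i}(a)|^{3/2}\le2^{-k}\},\qquad
\beta_{i,k}=2^{-k}|Y_{i,k}|,
\end{equation*}
so that $\sum_{k}\beta_{i,k}\le2$. Given
$\mathbf{k}=(k_{1},k_{2},k_{3})$, write $Y_{i}=Y_{i,k_{i}}$ and put
\begin{equation*}
\tau(\mathbf{k})=2^{-\frac23(k_{1}+k_{2}+k_{3})}
\|\one_{Y_{1}}*\one_{Y_{2}}*\one_{Y_{3}}\|_{2}.
\end{equation*}
The values of this convolution add up to $|Y_{1}||Y_{2}||Y_{3}|$. By
\eqref{eq:direct}, each of them is at most $\min_{i}|Y_{i}|$. Therefore
\begin{equation}
\label{eq:tau}
\tau(\mathbf{k})\le
(\beta_{1,k_{1}}+\beta_{2,k_{2}}+\beta_{3,k_{3}})^{2}\,
2^{-(\max k_{i}-\min k_{i})/6}.
\end{equation}
It follows that $\sum_{\mathbf{k}}\tau(\mathbf{k})^{1/2}\ll1$, and hence
\begin{equation}
\label{eq:Young}
\|c_{1}*c_{2}*c_{3}\|_{2}\le\sum_{\mathbf{k}}\tau(\mathbf{k})
\ll\max_{\mathbf{k}}\tau(\mathbf{k})^{1/2}\ll1.
\end{equation}

We may assume that the left side of \eqref{eq:Young} exceeds
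$\epsilon$. It then suffices to find an $r$-simple set
$X\subseteq A_{1}$ with $r\lesssim1$ and
$\|c_{1}\one_{X}\|_{3/2}\gtrsim1$. Choose $\mathbf{k}$ with
$\tau(\mathbf{k})\gg\epsilon^{2}$. By \eqref{eq:tau} we have
$\max k_{i}-\min k_{i}\lesssim1$. With $N=2^{k_{1}}$ this gives
\begin{equation}
\label{eq:many}
|Y_{i}|\lesssim N,\qquad
\|\one_{Y_{1}}*\one_{Y_{2}}*\one_{Y_{3}}\|_{2}^{2}\gtrsim N^{4}.
\end{equation}

The last quantity counts six-term correlations, and we now follow
Bourgain's argument from \cite[Section 6]{KKW}. Let $W=Y_{1}+Y_{2}$.
Let $F_{i}$ be the Fourier transform of $\one_{Y_{i}}$, and give the
dual group of $Z$ its probability measure. By \eqref{eq:direct},
$F_{i}F_{j}$ is the Fourier transform of $\one_{Y_{i}+Y_{j}}$ for
$i\ne j$. So $\|F_{i}F_{j}\|_{2}\lesssim N$ and
$\|F_{i}F_{j}\|_{\infty}\lesssim N^{2}$. By \eqref{eq:many} and
H\"older's inequality,
\begin{equation*}
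N^{4}\lesssim\|F_{1}F_{2}F_{3}\|_{2}^{2}
\le\|F_{1}F_{2}\|_{4}\|F_{1}F_{3}\|_{4}\|F_{2}F_{3}\|_{2}
\lesssim\mathsf{E}(W)^{1/4}N^{5/2}.
\end{equation*}
Thus
\begin{equation*}
N^{6}\lesssim\mathsf{E}(W)\le|W|^{3}\lesssim N^{6}.
\end{equation*}
Theorems~\ref{thm:BSG} and~\ref{thm:GR} now give a subgroup $\Gamma$
and a progression $P$ of dimension at most $r$, where
$1\le r\lesssim1$, such that
\begin{equation*}
|(P+\Gamma)\cap W|\gtrsim N^{2},\qquad
|P+\Gamma|\lesssim|W|\le K^{2}.
\end{equation*}
Since $p$ is large in terms of $\epsilon$ and $K$, the subgroup
$\Gamma$ is trivial, and $P$ is $r$-simple by
Lemma~\ref{lem:progression}. Finally,
\begin{equation*}
N^{2}\lesssim|P\cap W|\le\sum_{y\in Y_{2}}|(P-y)\cap Y_{1}|.
\end{equation*}
So for some $y$ the set $X=(P-y)\cap Y_{1}$ has $|X|\gtrsim N$. This
set is $r$-simple, and
$\|c_{1}\one_{X}\|_{3/2}^{3/2}\ge|X|/(2N)\gtrsim1$.
\end{proof}

\section{Proof of Lemma \ref{lem:square}}
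\label{sec:square}

We begin with an inequality at the exponent $3$, which corresponds to
$q=6$.

\begin{lemma}
\label{lem:cubic}
For $i=1,2,3$, let $\mathcal{I}_{i}$ be a finite family of disjoint
subarcs of $B_{i}$. Then for all $u_{I}\in L^{3}(\T)$,
\begin{equation*}
\Big|\int\prod_{i=1}^{3}\sum_{I\in\mathcal{I}_{i}}\Pi_{I}u_{I}\Big|
\ll\prod_{i=1}^{3}
\Big(\sum_{I\in\mathcal{I}_{i}}\|u_{I}\|_{3}^{3/2}\Big)^{2/3}.
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{eq:sector} we may assume that the $u_{I}$ are trigonometric
polynomials. Put $U_{i}=\sum_{I\in\mathcal{I}_{i}}\Pi_{I}u_{I}$ and
$\Delta_{k}=\E_{M_{k}}-\E_{M_{k+1}}$. If $\xi_{i}\in\Sigma_{B_{i}}$ and
$\xi_{1}+\xi_{2}+\xi_{3}=0$, then \eqref{eq:max} forces
$\|\xi_{1}\|=\|\xi_{2}\|=\|\xi_{3}\|$. Hence
\begin{equation*}
\Big|\int U_{1}U_{2}U_{3}\Big|
=\Big|\sum_{k}\int\prod_{i=1}^{3}\Delta_{k}U_{i}\Big|
\le\prod_{i=1}^{3}\Big(\sum_{k}\|\Delta_{k}U_{i}\|_{3}^{3}\Big)^{1/3}.
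\end{equation*}
Fix $i$, and consider the operator
$(u_{I})_{I}\mapsto(\sum_{I}\Delta_{k}\Pi_{I}u_{I})_{k}$. The sectors
are disjoint, so it is a contraction from $\ell^{2}(L^{2})$ to
$\ell^{2}(L^{2})$. By \eqref{eq:norm} and \eqref{eq:shell}, each
$\Delta_{k}\Pi_{I}$ is a difference of two conditional expectations.
So the operator has norm at most $2$ from $\ell^{1}(L^{\infty})$ to
$\ell^{\infty}(L^{\infty})$. By interpolation it is bounded from
$\ell^{3/2}(L^{3})$ to $\ell^{3}(L^{3})$.
\end{proof}

To reach exponents slightly above $6$ we use the analytic perturbation
argument of Iwaniec and Sbordone \cite{IS}.

\begin{proof}[Proof of Lemma \ref{lem:square}]
For each occupied cell $I$ put
\begin{equation*}
\phi_{I}=\left(\frac{|g_{I}|^{2}}{D^{2}\mu_{I}}\right)^{q/6},
\end{equation*}
so that $\|\phi_{I}\|_{3}\le1$. Let
$\Phi_{i}=\sum_{I\subseteq B_{i}}\mu_{I}^{2/3}\phi_{I}$. We have
$Q_{i}=D^{2}\sum_{I\subseteq B_{i}}\mu_{I}^{2/3}\phi_{I}^{6/q}$, with
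at most $K$ terms and with $\mu_{I}\le1$. So for large $L$,
\begin{equation*}
Q_{i}^{q/6}\le K^{q/6-1}D^{q/3}\Phi_{i}\le2D^{q/3}\Phi_{i}.
\end{equation*}
It therefore suffices to show that $\int\Phi_{1}\Phi_{2}\Phi_{3}\ll1$.

We claim that
\begin{equation}
\label{eq:almost}
\|\phi_{I}-\Pi_{I}\phi_{I}\|_{3}\ll(q-6)+D^{-1}.
\end{equation}
Write $\phi=\phi_{I}$ and $\theta=1-6/q\in[0,1/7]$, and let
$\Pi'u=u-\Pi_{I}u-\int u$. By \eqref{eq:chords} we have
$\Pi'(\phi^{1-\theta})=0$. Let $\chi$ be a simple function with
$\|\chi\|_{3/2}=1$, and consider the holomorphic function
\begin{equation*}
F(w)=\int\Pi'(\phi^{1-w})\,\chi|\chi|^{w/2},\qquad|w|<1/2,
\end{equation*}
where all powers of zero are taken to be zero. If $t=\operatorname{Re}w$,
then $\phi^{1-w}$ has norm at most $1$ in $L^{3/(1-t)}$, and
$\chi|\chi|^{w/2}$ has norm $1$ in the dual space $L^{3/(2+t)}$. Since
$2\le3/(1-t)\le6$, \eqref{eq:sector} shows that $|F(w)|\ll1$. By
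Cauchy's estimate, $|F'|\ll1$ on $[0,1/7]$. As $F(\theta)=0$, we get
$|F(0)|\ll\theta$. Taking the supremum over $\chi$ gives
$\|\Pi'\phi\|_{3}\ll q-6$. Moreover,
\begin{equation*}
\int\phi\le\Big(\int\phi^{1-\theta}\Big)^{1/2}
\Big(\int\phi^{1+\theta}\Big)^{1/2}\le D^{-1}.
\end{equation*}
This proves \eqref{eq:almost}.

For large $L$, the left side of \eqref{eq:almost} is at most $1/K$. Let
$U_{i}=\sum_{I\subseteq B_{i}}\mu_{I}^{2/3}\Pi_{I}\phi_{I}$. Since
$\sum_{I\subseteq B_{i}}\mu_{I}^{2/3}\le K^{1/3}$, we have
\begin{equation*}
\|\Phi_{i}\|_{3}\le K^{1/3},\qquad\|\Phi_{i}-U_{i}\|_{3}\le K^{-2/3}.
\end{equation*}
By H\"older's inequality, $\int\Phi_{1}\Phi_{2}\Phi_{3}$ and
$\int U_{1}U_{2}U_{3}$ differ by at most $7$. Finally,
Lemma~\ref{lem:cubic} with $u_{I}=\mu_{I}^{2/3}\phi_{I}$ gives
\begin{equation*}
\Big|\int U_{1}U_{2}U_{3}\Big|
\ll\prod_{i=1}^{3}\Big(\sum_{I\subseteq B_{i}}\mu_{I}\Big)^{2/3}\le1.
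\qedhere
\end{equation*}
\end{proof}

\end{document}
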